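\documentclass[12pt]{amsart}

\title{The Avramov--F\'elix conjecture holds after completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
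\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cat}{cat}

\begin{document}

\begin{abstract}
The Avramov--F\'elix conjecture asks for a free Lie algebra on two generators in the homotopy Lie algebra of a rationally hyperbolic space of finite LS category, or of a local ring that is not a complete intersection. We prove that, for all such spaces and rings, there is one in the \emph{completed} homotopy Lie algebra. In fact two generic even elements of high filtration satisfy no relation, not even one given by a power series. It follows that the homotopy Lie algebra itself satisfies no polynomial identity. The same argument shows that every finitely generated pro-$p$ group of exponential growth contains a non-abelian free pro-$p$ subgroup.
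\end{abstract}

\maketitle

\section{Introduction}

Throughout, a space is simply connected and has rational homology of finite type. Let $X$ be a space of finite rational LS category, and let $L_X=\pi_*(\Omega X)\otimes\Q$ be its homotopy Lie algebra. Either $L_X$ is finite dimensional, or it grows at least exponentially, and then $X$ is called \emph{rationally hyperbolic}. A commutative noetherian local ring $R$ also has a homotopy Lie algebra $\pi^*(R)$, which is finite dimensional exactly when $R$ is a complete intersection. The Avramov--F\'elix conjecture \cite{avramovFree,fhtCat2} predicts that in both settings an infinite dimensional homotopy Lie algebra contains a free Lie algebra on two generators.

Free subalgebras have been found under additional hypotheses. For example, Bubenik \cite[Corollary 1.6]{bubenik} obtains one from a separated Lie model of finite length if the last attaching map is not inert, apart from one exceptional case. Here we make no additional hypothesis, but we allow the generators to be infinite sums of homogeneous elements.

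Our graded Lie algebras are defined over a field $\kk$, have finite type, and live in positive degrees. For such a Lie algebra $L$, with universal enveloping algebra $UL$, put
\[
\hL=\prod_n L_n,\qquad \hL^{\ev}_{\geq q}=\prod_{n\geq q,\ n\text{ even}}L_n,\qquad \widehat{UL}=\prod_n (UL)_n .
\]
These are complete metric spaces, in which two elements are close if they agree up to a high degree. A property holds for a \emph{generic} point of a complete metric space if it holds on a countable intersection of dense open sets. By Baire's theorem it then holds on a dense set. Let $\kk\lla\xi_1,\ldots,\xi_r\rra$ be the algebra of power series in noncommuting variables.

\begin{defn}\label{def:free}
Let $x=(x_1,\ldots,x_r)$ be a tuple in $\hL^{\ev}_{\geq 1}$. Call $x$ \emph{$\ell$-free} if every $w\in\kk\lla\xi_1,\ldots,\xi_r\rra$ with $w(x)=0$ in $\widehat{UL}$ involves only monomials of length $>\ell$. Call $x$ \emph{analytically free} if it is $\ell$-free for all $\ell$, that is, if $w\mapsto w(x)$ is injective.
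\end{defn}

An analytically free tuple freely generates a free Lie subalgebra of $\hL$, whose closure is the completed free Lie algebra on $r$ generators.

\begin{theorem}\label{thm:main}
Let $L$ be the homotopy Lie algebra of either
\begin{enumerate}
\item a rationally hyperbolic space of finite rational LS category, or
\item a commutative noetherian local ring that is not a complete intersection.
\end{enumerate}
Then there is a $\lambda>1$ such that, whenever $r<\lambda^q$, a generic $r$-tuple in $\hL^{\ev}_{\geq q}$ is analytically free. In particular, $\hL$ contains the completed free Lie algebra on two generators as a closed subalgebra.
\end{theorem}

So any two classes of large even degree become free generators after adding terms of arbitrarily high degree. The generators obtained in this way are not homogeneous. We do not prove the conjecture in its original form, which asks for homogeneous generators in $L$.

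Theorem~\ref{thm:main} is a combination of two algebraic results. The \emph{growth rate} of a graded vector space $M$ is $\limsup_n(\dim M_n)^{1/n}$. The Lie algebra $L$ has \emph{finite depth} if $\Ext^d_{UL}(\kk,UL)\neq0$ for some $d$.

\begin{theorem}\label{thm:depth}
Let $L$ be a graded Lie algebra of finite depth such that the sequence $\dim L_n$ is unbounded. Then $L$ has a finitely generated graded subalgebra of growth rate greater than $1$.
\end{theorem}

\begin{theorem}\label{thm:growth}
Let $L$ be a graded Lie algebra with a finitely generated graded subalgebra $E$ such that $UE$ has growth rate $\lambda>1$. If $r<\lambda^q$, then a generic $r$-tuple in $\hL^{\ev}_{\geq q}$ is analytically free. Moreover, for each $\ell$ the $\ell$-free $r$-tuples form an open set.
\end{theorem}

The Lie algebras of Theorem~\ref{thm:main} are known to satisfy the hypotheses of Theorem~\ref{thm:depth} (see Section~\ref{section:background}), so Theorem~\ref{thm:main} follows. It has consequences that do not mention the completion.

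\begin{corollary}\label{cor:pi}
Let $L$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item For every nonzero multilinear Lie polynomial $f$ there are homogeneous $z_i\in L$, of arbitrarily large even degrees, with $f(z_1,\ldots,z_k)\neq0$. So $L_{\mathrm{even}}$ satisfies no polynomial identity.
\item Every finite dimensional nilpotent Lie algebra over $\kk$ is a quotient of a (not necessarily graded) subalgebra of $L_{\mathrm{even}}$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $f$ vanishes on homogeneous elements of even degrees $\geq q$, then by multilinearity and continuity it vanishes on $\hL^{\ev}_{\geq q}$. This contradicts Theorem~\ref{thm:main}. For (2), the $\ell$-free tuples form a nonempty open set, so one of them consists of finite sums. The subalgebra it generates maps onto the free nilpotent Lie algebra of rank $r$ and class $\ell$.
\end{proof}

The completion also occurs in topology, and gives an alternative of Tits type for the following group of homotopy classes.

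\begin{corollary}
Let $X$ be a space of finite rational LS category, with rationalization $X_\Q$. Either
\begin{enumerate}
\item $L_X$ is finite dimensional and $[\CP^\infty,\Omega X_\Q]$ is nilpotent, or
\item $[\CP^\infty,\Omega X_\Q]$ contains a free group on two generators.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $L=L_X$. The space $\Omega X_\Q$ is a product of rational Eilenberg--Mac\,Lane spaces. So the elements of the group correspond to the coalgebra maps $g:H_*(\CP^\infty;\Q)\to H_*(\Omega X;\Q)=UL$, multiplied by convolution. Let $\{b_n\}$ be the basis dual to the powers of a generator of $H^2(\CP^\infty;\Q)$. Then $g\mapsto\sum g(b_n)$ identifies the group with the group of even grouplike elements of $\widehat{UL}$, which is $\exp\hL^{\ev}_{\geq1}$. This is nilpotent if $L$ is finite dimensional. Otherwise there is an analytically free pair $(x_1,x_2)$, and by the Magnus embedding $\exp x_1$ and $\exp x_2$ freely generate a free group.
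\end{proof}

The proof of Theorem~\ref{thm:growth} needs only a filtration, and so it applies to pro-$p$ groups as well.

\begin{theorem}\label{thm:prop}
Let $G$ be a finitely generated pro-$p$ group, let $J$ be the augmentation ideal of $\F_p[[G]]$, and let $D_n=G\cap(1+J^n)$. Suppose that $\bigoplus_n J^n/J^{n+1}$ has growth rate $\gamma>1$. If $r<\gamma^m$, then a generic $r$-tuple in $D_m$ freely generates a free pro-$p$ subgroup of $G$.
\end{theorem}

\begin{rem}
\begin{enumerate}
\item Homogeneous free generators are known for the rings in Theorem~\ref{thm:main} that have codepth at most three or are Gorenstein of codepth four \cite{avramovFree}. They are also known for certain spaces of category two \cite{felixThomas} and certain Lie algebras of depth one \cite{bogvadJacobsson}.
\item In the generality of Theorem~\ref{thm:main}, it was known that the radical of $L$ is finite dimensional and that few even elements are ad-nilpotent \cite{fhjlt,fhtPolydepth}. This rules out solvability and the Engel identities. Corollary~\ref{cor:pi} rules out all identities.
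\item F\'elix, Halperin and Thomas proved superpolynomial growth for non-solvable Lie algebras of finite depth \cite{fhtPolydepth}, and exponential growth under finite global dimension \cite{fhtGldim}; see also \cite{fhtAnnals}. We need Theorem~\ref{thm:depth} because a homotopy Lie algebra need not be finitely generated, so that its exponential growth does not suffice for Theorem~\ref{thm:growth}.
\item Zelmanov \cite{zelmanov} proved that Golod--Shafarevich pro-$p$ groups contain non-abelian free pro-$p$ subgroups; see \cite[Section 7]{ershov}. His result is the model for our statements. These groups have $\gamma>1$, so Theorem~\ref{thm:prop} extends it. Our proof does not use his theorems on Lie algebras with an identity.
\end{enumerate}
\end{rem}

\begin{example}
The bound $r<\lambda^q$ in Theorem~\ref{thm:growth} is close to optimal. Let $X$ be a wedge of $s\geq2$ copies of $S^3$. Then $L_X$ is free on $s$ generators of degree $2$, and $\lambda^2=s$. With $q=2$ the theorem covers every $r<s$. Now let $r>s$. On a nonempty open set of tuples, the degree $2$ components of $x_1,\ldots,x_s$ are linearly independent. There $x_{s+1}$ is a power series in $x_1,\ldots,x_s$, so the tuple is not analytically free.
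\end{example}

We prove Theorem~\ref{thm:depth} in Section~\ref{section:depth}, and Theorems \ref{thm:growth} and \ref{thm:prop} in Section~\ref{section:generic}. The appendix contains a result on sets of words of exponential growth that is used in Section~\ref{section:generic}.

\section{Background}\label{section:background}

We refer to \cite{fhtBook} for rational homotopy theory and to \cite{avramovIFR} for local rings. The \emph{rational LS category} $\cat_\Q X$ is the least LS category of a space with the rational homotopy type of $X$. It is finite for every finite complex. The Samelson product makes $L_X$ a graded Lie algebra over $\Q$, with $UL_X\cong H_*(\Omega X;\Q)$. For a local ring $R$ with residue field $\kk$, the graded Lie algebra $\pi^*(R)$ over $\kk$ satisfies $U\pi^*(R)\cong\Ext_R(\kk,\kk)$. We write its grading as a lower index.

We write $|a|$ for the degree of $a$, and $[a,b]=ab-(-1)^{|a||b|}ba$. To include characteristics $2$ and $3$, graded Lie algebras are understood as in \cite[Section 10.1]{avramovIFR}, with a squaring operation on odd elements. The algebra $UL$ is a graded Hopf algebra in which the elements of $L$ are primitive. Filter it by the number of factors from $L$. By the Poincar\'e--Birkhoff--Witt theorem, the associated graded algebra is the tensor product of the polynomial algebra on $L_{\mathrm{even}}$ and the exterior algebra on $L_{\mathrm{odd}}$. Modules over $UL$ are graded, and $\Ext$ is taken in the graded sense.

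We need only the following two facts about spaces and rings.

\begin{theorem}[{\cite{fhjlt}; see also \cite[Section 35]{fhtBook}}]
The homotopy Lie algebra of a space of finite rational LS category, or of a commutative noetherian local ring, has finite depth.
\end{theorem}

\begin{theorem}[{\cite{fhtIHES}, \cite[Section 33]{fhtBook}, \cite[Section 8.2]{avramovIFR}}]
If $L$ is as in Theorem~\ref{thm:main}, then the sequence $\dim L_n$ is unbounded.
\end{theorem}

We also need some combinatorics of words. Take a finite, totally ordered alphabet whose letters have positive integer degrees. The degree of a word is the sum of the degrees of its letters. Write $u\prec v$ if $u$ and $v$ have different letters at some position, and $u$ has the smaller letter at the first such position. This is a partial order, which is total on the words of a given degree. If $u\prec v$, then $wuw'\prec wvw''$ for all words $w,w',w''$. A \emph{factor} of a word is a consecutive subword. A set of words is \emph{factorial} if it contains all factors of its members.

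A nonempty word $u$ is \emph{regular} (a Lyndon--Shirshov word) if $v\prec u$ for every proper nonempty suffix $v$ of $u$. A regular word that is not a letter is a product $u=u'u''$ of two regular words \cite[Section 5.1]{lothaire}, and then $u''u'\prec u$. Define $[u]=u$ for a letter and $[u]=[[u'],[u'']]$ otherwise. By induction, in the free associative algebra,
\begin{equation}\label{eq:leading}
[u]=u+(\text{a linear combination of smaller words of the same degree}).
\end{equation}

Suppose that the letters are homogeneous generators of a graded algebra $A'$. A word is \emph{normal} if its value in $A'$ is not a linear combination of the values of smaller words of the same degree. The normal words form a factorial set and give a basis of $A'$.

\section{Producing subalgebras of exponential growth}\label{section:depth}

In this section $L$ is as in Theorem~\ref{thm:depth} and $A=UL$. As in \cite{fhtPolydepth}, we dualize the depth condition to obtain a nonzero homology class, which involves only finitely many elements of $L$. We then show that this class would vanish if there were too few brackets in high degrees.

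Let $O=\bigoplus_n O^n$, where $O^n=\Hom(A_n,\kk)$. It is an algebra, with product dual to the coproduct of $A$, and a right $A$-module by $(f\cdot a)(b)=f(ab)$. In particular $f\cdot a=0$ if $|f|<|a|$. Since $a\in L$ is primitive, it acts as a derivation:
\begin{equation}\label{eq:leibniz}
(gf)\cdot a=g(f\cdot a)+(-1)^{|f||a|}(g\cdot a)f .
\end{equation}
The space $\Ext^d_A(\kk,A)$ is the graded dual of $\Tor_d^A(O,\kk)$. The latter is the homology of the bar complex $O\otimes (A_{>0})^{\otimes *}$, with differential
\begin{multline*}
\partial\bigl(f[a_1|\cdots|a_p]\bigr)=(f\cdot a_1)[a_2|\cdots|a_p]\\
+\sum_{i=1}^{p-1}(-1)^if[a_1|\cdots|a_ia_{i+1}|\cdots|a_p].
\end{multline*}
We call $f$ the \emph{coefficient} and the $a_i$ the \emph{entries}. The differential preserves the internal degree $\sum|a_i|-|f|$.

\begin{lemma}\label{lemma:entries}
Every homogeneous class in $\Tor^A_d(O,\kk)$ is represented by a homogeneous cycle in $O\otimes L^{\otimes d}$.
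\end{lemma}

\begin{proof}
Filter the bar complex by the total number of factors from $L$ in the entries. The first term of $\partial$ lowers this filtration. So the associated graded complex is the tensor product of $O$ with the reduced bar complex of a tensor product of a polynomial algebra and an exterior algebra. That algebra is Koszul, so the $d$th homology of the associated graded complex lies in filtration exactly $d$. A $d$-cycle of filtration $s>d$ is therefore homologous to one of filtration $s-1$. The $d$-chains of filtration $d$ are the elements of $O\otimes L^{\otimes d}$.
\end{proof}

\begin{lemma}\label{lemma:T}
For $z\in L_n$ and $\zeta\in O^n$ there is an operator $T=T(z,\zeta)$ on $O\otimes L^{\otimes d}$ of the form
\begin{align}
T\bigl(f[a_1|\cdots|a_d]\bigr)={}&\pm\zeta(f\cdot z)[a_1|\cdots|a_d]\label{eq:T1}\\
&+\sum_{i=1}^d\pm\,\zeta f\bigl[a_1|\cdots|[a_i,z]|\cdots|a_d\bigr]\label{eq:T2}\\
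&+\sum_{i=1}^d\pm\,(\zeta\cdot a_1)f[a_2|\cdots|a_i|z|a_{i+1}|\cdots|a_d],\label{eq:T3}
\end{align}
with signs depending only on $i$ and on the degrees, that has the following property. If $c\in O\otimes L^{\otimes d}$ is a cycle of internal degree $e$, then $Tc$ is a cycle of internal degree $e$, homologous to $-(-1)^{ne}\zeta(z)c$.
\end{lemma}

\begin{proof}
Put $\varepsilon_i=(-1)^{n(|a_{i+1}|+\cdots+|a_p|)}$ and
\[
h\bigl(f[a_1|\cdots|a_p]\bigr)=\sum_{i=0}^p(-1)^i\varepsilon_i\,f[a_1|\cdots|a_i|z|a_{i+1}|\cdots|a_p].
\]
In $\theta=\partial h+h\partial$, the terms in which $z$ is not multiplied with a neighbor cancel in pairs. The remaining terms give
\begin{multline*}
\theta\bigl(f[a_1|\cdots|a_p]\bigr)=\varepsilon_0(f\cdot z)[a_1|\cdots|a_p]\\
+\sum_{i=1}^p\varepsilon_i\,f\bigl[a_1|\cdots|[a_i,z]|\cdots|a_p\bigr].
\end{multline*}
Let $\zeta$ act on chains by multiplying coefficients on the left. By \eqref{eq:leibniz}, on chains with entries in $L$ we have $\partial\zeta=\zeta\partial+\iota$, where
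\[
\iota\bigl(f[a_1|\cdots|a_p]\bigr)=(-1)^{|f||a_1|}(\zeta\cdot a_1)f[a_2|\cdots|a_p].
\]
For the cycle $c$ we obtain $\partial(\zeta hc)=\zeta\theta c+\iota hc$. The summand $i=0$ of $h$ contributes $(-1)^{ne}\zeta(z)c$ to $\iota hc$. Let $h'$ be the sum of the other summands of $h$, and put $T=\zeta\theta+\iota h'$.
\end{proof}

Since $L$ has finite depth, Lemma~\ref{lemma:entries} gives a $d$ and a homogeneous cycle $c$ that is not a boundary and is a finite sum of terms $f[v_1|\cdots|v_d]$ with $v_i\in L$. We take all $f$ and $v_i$ homogeneous. Let $V$ be the finite set of entries that occur, and let $D$ bound the degrees of all the entries and coefficients.

\begin{prop}\label{prop:inject}
Let $n>D$, and let $Z_0,\ldots,Z_d$ be subspaces of $L_n$ whose sum is direct. For $i<j$ consider the linear maps $\beta:Z_i\otimes Z_j\to L$ given by
\begin{equation}\label{eq:beta}
z_i\otimes z_j\mapsto[z_i,z_j],\qquad z_i\otimes z_j\mapsto[[v,z_i],z_j]\quad(v\in V).
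\end{equation}
Extend each of them to $Z_0\otimes\cdots\otimes Z_d$ by the identity on the other factors. Then the common kernel of all these maps is zero.
\end{prop}

\begin{proof}
Choose $\zeta_j\in O^n$ vanishing on $Z_i$ for all $i\neq j$. For $z_j\in Z_j$ put $T_j=T(z_j,\zeta_j)$. The chain $T_d\cdots T_0c$ is multilinear in the $z_j$, so it defines a linear map $\Theta$ on $Z_0\otimes\cdots\otimes Z_d$. By Lemma~\ref{lemma:T}, $\Theta(\omega)$ is homologous to $\pm(\zeta_0\otimes\cdots\otimes\zeta_d)(\omega)\,c$.

Expand $T_d\cdots T_0c$ using \eqref{eq:T1}--\eqref{eq:T3}. Call an entry \emph{new} if it involves some $z_i$, and \emph{old} otherwise. Old entries lie in $V$. We claim that, before $T_j$ is applied, the coefficient of each nonzero term is a product of a coefficient of $c$ and of elements $\zeta_i$ and $\zeta_i\cdot v$, with $i<j$ and $v\in V$. This is clear for $j=0$. Suppose that it holds for $j$. Then $z_j$ annihilates each factor, either for degree reasons or because $\zeta_i(z_j)=0$. So by \eqref{eq:leibniz} the term \eqref{eq:T1} of $T_j$ vanishes. Also, a new entry is either some $z_i$ with $i<j$ or has degree greater than $n$. So the terms \eqref{eq:T3} vanish unless $a_1$ is old. This proves the claim for $j+1$.

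Thus, in a nonzero term, each $T_j$ does one of two things. It may remove an old entry and create a new entry $z_j$ or $[v,z_j]$, or it may replace a new entry by its bracket with $z_j$. There are $d$ old entries at the start and $d+1$ operators, so the second case occurs. The first time it occurs, it creates an entry $[z_i,z_j]$ or $[[v,z_i],z_j]$ with $i<j$. The final term depends linearly on this entry, and has no other dependence on $z_i$ and $z_j$. Hence it factors through one of the maps in the statement.

Therefore $\Theta(\omega)=0$ for $\omega$ in the common kernel. Since $c$ is not a boundary, $(\zeta_0\otimes\cdots\otimes\zeta_d)(\omega)=0$. The restrictions $\zeta_j|_{Z_j}$ are arbitrary, so $\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
If $d=0$, then Proposition~\ref{prop:inject} says that $L_n=0$ for $n>D$. So $d\geq1$. Let $C=\binom{d+1}{2}(\#V+1)$ be the number of maps \eqref{eq:beta}, and let $\varepsilon=1/(4C(d+1)^2)$.

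Let $n>D$, and let $Z\subset L_n$ be a subspace with $\varepsilon\dim Z\geq2$. It contains a direct sum of $d+1$ subspaces, each of dimension
\[
N=\left\lfloor\frac{\dim Z}{d+1}\right\rfloor\geq\frac{\dim Z}{2(d+1)} .
\]
By Proposition~\ref{prop:inject}, $N^{d+1}\leq N^{d-1}\sum_\beta\operatorname{rank}\beta$. So the image $Z'$ of some $\beta$ has dimension at least $N^2/C$. That is,
\[
\varepsilon\dim Z'\geq(\varepsilon\dim Z)^2,\qquad Z'\subset L_{n'},\qquad 2n\leq n'\leq 2n+D .
\]
Also $Z'$ lies in the subalgebra generated by $V$ and $Z$.

Since $\dim L_n$ is unbounded, there is an $n_0>D$ with $\varepsilon\dim L_{n_0}\geq2$. Let $E$ be generated by $V$ and $L_{n_0}$. Starting from $L_{n_0}$ and iterating, we obtain degrees $n_0<n_1<\cdots$ with $n_t+D\leq2^t(n_0+D)$ and $\dim E_{n_t}\geq2^{2^t}$. So $E$ has growth rate at least $2^{1/(n_0+D)}$.
\end{proof}

\section{Properties of generic elements}\label{section:generic}

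We prove Theorems \ref{thm:growth} and \ref{thm:prop} together. The idea is that a relation at a generic point persists, in a modified form, at all nearby points. We can therefore differentiate it, at the cost of an error of small rank. Repeating this gives a multilinear identity that holds up to errors of small rank, and such an identity is incompatible with exponential growth. For a fixed relation holding on a coset in a pro-$p$ group, the passage to a multilinear identity is due to Wilson and Zelmanov \cite{wilsonZelmanov}.

Let $\Lambda$ be a $\kk$-algebra, complete and separated for a filtration $\Lambda=F^0\supset F^1\supset\cdots$ with $F^iF^j\subset F^{i+j}$. Assume that $A=\gr\Lambda$ is connected and of finite type. Let $L\subset A_{>0}$ be a graded subspace closed under graded commutators. For even $n$, let $\sigma:L_n\to F^n$ be a linear lifting of the inclusion $L_n\subset F^n/F^{n+1}$. Finally, let $q\geq1$, let $\kappa\in\{0,1\}$, and let $\cG\subset F^q$ be a nonempty closed subset with the following property. For all $x\in\cG$, all even $n\geq q$ and all $z\in L_n$, there is an $x'\in\cG$ with
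\begin{equation}\label{eq:perturb}
x'\equiv x+\sigma(z)(1+\kappa x)\pmod{F^{2n}} .
\end{equation}
We will take $\kappa=0$ for Lie algebras and $\kappa=1$ for groups. Definition~\ref{def:free} makes sense for tuples in $\cG$, with $\Lambda$ in place of $\widehat{UL}$.

\begin{theorem}\label{thm:filtered}
Suppose that finitely many homogeneous elements of $L$ generate a subalgebra $A'\subset A$ of growth rate $\lambda>1$, and let $r<\lambda^q$. Then a generic point of $\cG^r$ is analytically free, and for each $\ell$ the $\ell$-free points form an open set.
\end{theorem}

Fix $\mu$ with $r^{1/q}<\mu<\lambda$. Let $P_j$ be the space of multilinear expressions in variables $\eta_1,\ldots,\eta_j$ with coefficients in $\Lambda$. Precisely, $P_j$ is the direct sum, over the permutations $\pi$ of $\{1,\ldots,j\}$, of copies of the completed tensor power $\Lambda^{\widehat\otimes(j+1)}$. We write its elementary tensors as
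\[
a_0\,\eta_{\pi(1)}\,a_1\cdots\eta_{\pi(j)}\,a_j ,
\]
and filter it by the sum of the filtrations of the $a_i$. Thus $P_0=\Lambda$. For $p\in P_j$ and $z\in L_n$, with $n$ even, let $p\langle z\rangle\in P_{j-1}$ be obtained by substituting $\sigma(z)$ for the last variable $\eta_j$. If $p\in F^mP_j$, then $p\langle z\rangle\in F^{m+n}P_{j-1}$.

\begin{defn}
For $m\geq0$ define the subspace $N_j(m)\subset P_j$ of \emph{$m$-negligible} elements by induction on $j$. Put $N_0(m)=F^{m+1}\Lambda$. For $j\geq1$, let $p\in N_j(m)$ if the linear maps
\[
L_n\to P_{j-1}/N_{j-1}(m+n),\qquad z\mapsto p\langle z\rangle,
\]
have rank $O(\mu^n)$ as $n\to\infty$ through even values.
\end{defn}

Since rank is subadditive, $N_j(m)$ is indeed a subspace. Induction on $j$ also gives
\begin{equation}\label{eq:N}
N_j(m+1)\subset N_j(m),\qquad F^{m+1}P_j\subset N_j(m).
\end{equation}
The next lemma is where the growth of $A'$ enters. It uses Theorem~\ref{thm:words}, which is proved in the appendix.

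\begin{lemma}\label{lemma:notNegligible}
Let $f\in P_k$ be a multilinear polynomial with coefficients in $\kk$, in which $\eta_1\eta_2\cdots\eta_k$ has a nonzero coefficient. Then $f\notin N_k(0)$.
\end{lemma}

\begin{proof}
Order the generators of $A'$, and apply Theorem~\ref{thm:words} to the set of normal words to obtain a set $\cT$ of sequences. Suppose that $f\in N_k(0)$. For $j=k,k-1,\ldots,1$ in turn, we choose a word $u_j$ and an element $z_j\in L_{|u_j|}$ such that
\begin{enumerate}
\item $(u_j,\ldots,u_k)\in\cT$,
\item $z_j$ is $u_j$ plus a linear combination of smaller words of the same degree, and
\item $f\langle z_k\rangle\cdots\langle z_j\rangle\in N_{j-1}(|u_j|+\cdots+|u_k|)$.
\end{enumerate}
Assume that the choices with index greater than $j$ have been made. Put $p=f\langle z_k\rangle\cdots\langle z_{j+1}\rangle$ and $m=|u_{j+1}|+\cdots+|u_k|$, so that $p\in N_j(m)$. The words $u$ with $(u,u_{j+1},\ldots,u_k)\in\cT$ are regular and of even degree, and they form a set of growth rate at least $\lambda>\mu$. So, for some even $n$, the number of these words of degree $n$ exceeds the rank of the map $L_n\to P_{j-1}/N_{j-1}(m+n)$ defined by $p$. Hence some linear combination of the corresponding brackets $[u]\in L_n$, with coefficients not all zero, is in the kernel. Let $u_j$ be the largest word with a nonzero coefficient, and let $z_j$ be the combination divided by this coefficient. Then (1) and (3) hold, and (2) follows from \eqref{eq:leading}.

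For $j=1$, condition (3) says that $f(z_1,\ldots,z_k)=0$ in $A$. But $u_1\succ\cdots\succ u_k$, so the product of the $u_j$ in any other order is smaller than $u_1\cdots u_k$. By (2), $f(z_1,\ldots,z_k)$ is a nonzero multiple of $u_1\cdots u_k$ plus a linear combination of smaller words. This is a contradiction, since $u_1\cdots u_k$ is normal.
\end{proof}

Let $\Phi_j$ be the space of noncommutative power series over $\kk$ in $\xi_1,\ldots,\xi_r$ and $\eta_1,\ldots,\eta_j$ whose monomials contain each $\eta_i$ exactly once. The \emph{order} of a series is the least number of letters $\xi$ in one of its monomials. The series of order greater than $\ell$ form a subspace $\Phi_j^{>\ell}$ of finite codimension. For $x\in\cG^r$, substituting $x_i$ for $\xi_i$ gives a linear map $\Phi_j\to P_j$, written $\varphi\mapsto\varphi(x)$. It sends series of order at least $\ell$ into $F^{q\ell}P_j$. Put
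\[
I_j(x)=\{\varphi\in\Phi_j : \varphi(x)\in N_j(m)\text{ for all }m\},
\]
and let $I_j^\ell(x)$ be the image of $I_j(x)$ in $\Phi_j/\Phi_j^{>\ell}$. Thus $I_0(x)$ is the space of relations satisfied by $x$, and $x$ is $\ell$-free if and only if $I_0^\ell(x)=0$.

\begin{lemma}\label{lemma:semicont}
Fix $j$, $\ell$ and $x$. Then $I_j^\ell(x')\subset I_j^\ell(x)$ for all $x'$ in a neighborhood of $x$.
\end{lemma}

\begin{proof}
Let $K_m(x)=\{\varphi\in\Phi_j:\varphi(x)\in N_j(m)\}$. By \eqref{eq:N}, these subspaces decrease with $m$, and $K_m(x)$ contains $\Phi_j^{>m}$ and depends only on $x$ modulo $F^{m+1}$. For each $h$, the images of the $K_m(x)$ in the finite dimensional space $\Phi_j/\Phi_j^{>h}$ stabilize to a subspace $S_h$. The projections $S_{h+1}\to S_h$ are onto. So any element of $S_\ell$ lifts to a series $\varphi$ whose image lies in $S_h$ for every $h$. In particular $\varphi\in K_m(x)+\Phi_j^{>m}=K_m(x)$ for every $m$. Therefore $S_\ell=I_j^\ell(x)$.

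Choose $m$ such that $K_m(x)$ has image $S_\ell$. If $x'\equiv x$ modulo $F^{m+1}$, then $I_j(x')\subset K_m(x')=K_m(x)$, and the lemma follows.
\end{proof}

\begin{defn}
Call $x\in\cG^r$ \emph{stable} if, for each $j$ and $\ell$, the subspace $I_j^\ell$ is constant on some neighborhood of $x$.
\end{defn}

\begin{lemma}\label{lemma:stable}
A generic point of $\cG^r$ is stable.
\end{lemma}

\begin{proof}
For fixed $j$ and $\ell$, the points near which $I_j^\ell$ is constant form an open set. In any nonempty open set, choose a point where $\dim I_j^\ell$ is least. By Lemma~\ref{lemma:semicont}, $I_j^\ell$ is constant near that point. So our open set is dense. There are only countably many pairs $(j,\ell)$.
\end{proof}

For $1\leq i\leq r$ define $\delta_i:\Phi_j\to\Phi_{j+1}$ by sending a monomial to the sum of all the ways of replacing one occurrence of $\xi_i$ by $\eta_{j+1}(1+\kappa\xi_i)$. This lowers the order by at most one, so it extends to series.

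\begin{prop}\label{prop:derivative}
If $x$ is stable, then $\delta_iI_j(x)\subset I_{j+1}(x)$ for all $i$ and $j$.
\end{prop}

\begin{proof}
Let $\varphi\in I_j(x)$, and put $p=(\delta_i\varphi)(x)$. Fix $m$. We must show that $p\in N_{j+1}(m)$. Let $n>\max(m,q)$ be even, and so large that $I_j^{m+1}(x')=I_j^{m+1}(x)$ whenever $x'\equiv x$ modulo $F^n$.

Given $z\in L_n$, change the $i$th coordinate of $x$ as in \eqref{eq:perturb}, and call the resulting tuple $x'$. By the choice of $n$, there is a $\varphi'\in I_j(x')$ such that $\varphi'-\varphi$ has order greater than $m+1$. Expanding $\varphi'(x')$ gives
\[
\varphi'(x')\equiv\varphi'(x)+(\delta_i\varphi')(x)\langle z\rangle\pmod{F^{2n}P_j}.
\]
Since $\delta_i(\varphi'-\varphi)$ has order at least $m+1$,
\[
(\delta_i\varphi')(x)\langle z\rangle\equiv p\langle z\rangle\pmod{F^{m+n+1}P_j}.
\]
Now $2n\geq m+n+1$ and $\varphi'(x')\in N_j(m+n)$. So by \eqref{eq:N},
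\[
p\langle z\rangle\equiv-\varphi'(x)\pmod{N_j(m+n)} .
\]
Although $\varphi'$ depends on $z$, the right side always lies in the image of the fixed map $\Phi_j\to P_j/N_j(m+n)$ given by evaluation at $x$. This map annihilates all series of order greater than $h=\lfloor(m+n)/q\rfloor$. Its rank is therefore at most the number of monomials of order at most $h$, which is at most $(h+1)(h+j)^jr^h$. This is $O(\mu^n)$, because $r^{1/q}<\mu$. So $p\in N_{j+1}(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filtered}]
The $\ell$-free points form an open set by Lemma~\ref{lemma:semicont}. By Lemma~\ref{lemma:stable}, it remains to show that $I_0(x)=0$ for a stable point $x$.

Suppose that $w\in I_0(x)$ is nonzero, of order $k$, and let $\xi_{i_1}\cdots\xi_{i_k}$ be one of its monomials. By Proposition~\ref{prop:derivative}, the series $\varphi=\delta_{i_k}\cdots\delta_{i_1}w$ lies in $I_k(x)$. Let $f$ be the sum of the terms of $\varphi$ that contain no letter $\xi$. The coefficient of $\eta_1\cdots\eta_k$ in $f$ is the coefficient of $\xi_{i_1}\cdots\xi_{i_k}$ in $w$, so it is nonzero. On the other hand, $\varphi(x)\in N_k(0)$ and $\varphi(x)-f\in F^1P_k\subset N_k(0)$. So $f\in N_k(0)$, contradicting Lemma~\ref{lemma:notNegligible}.
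\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Apply Theorem~\ref{thm:filtered} to $\Lambda=\widehat{UL}$, filtered by degree, with $A'=UE$, $\cG=\hL^{\ev}_{\geq q}$, $\kappa=0$, and $\sigma$ the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
Let $\Lambda=\F_p[[G]]$ and $F^{2n-1}=F^{2n}=J^n$. Then $A$ lies in even degrees, with $A_{2n}=J^n/J^{n+1}$. The map $g\mapsto g-1$ is a homomorphism from $D_n$ to the additive group $J^n/J^{2n}$. Let $L_{2n}$ be the image of $D_n$ in $A_{2n}$. We can then choose the linear lifting $\sigma$ so that each $\sigma(z)$, for $z\in L_{2n}$, is congruent modulo $J^{2n}=F^{4n}$ to $g-1$ for some $g\in D_n$. The identity $gh-hg=hg(g^{-1}h^{-1}gh-1)$ shows that $L$ is closed under commutators. The algebra $A$ is generated by $L_2=J/J^2$ and has growth rate $\lambda=\gamma^{1/2}$.

Take $q=2m$, $\cG=\{h-1:h\in D_m\}$ and $\kappa=1$. If $x=h-1$, then $gh-1=x+(g-1)(1+x)$, so \eqref{eq:perturb} holds. By Theorem~\ref{thm:filtered}, for a generic tuple $(h_1,\ldots,h_r)$ in $D_m$, the map $\F_p\lla\xi_1,\ldots,\xi_r\rra\to\Lambda$ sending $1+\xi_i$ to $h_i$ is injective. The elements $1+\xi_i$ freely generate a free pro-$p$ group \cite[Section 3.1]{ershov}, and so the $h_i$ do too.
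\end{proof}

\appendix

\section{Decreasing products of regular words}

Decreasing products of words have been used to study identities since Shirshov \cite{shirshov}; for Lie algebras see \cite{razmyslov}. Belov and Mikhailov \cite{belovMikhailov} use regular words to find free Lie subalgebras when the normal words are recognized by a finite automaton. Here the set of words is arbitrary, and we need exponentially many choices for each factor.

Fix $\lambda>1$. For a set $S$ of words, put $S(t)=\sum_{w\in S}t^{|w|}$. Call $S$ \emph{small} if $S(t)<\infty$ for some $t>1/\lambda$, and \emph{large} otherwise. So $S$ is large exactly when its growth rate is at least $\lambda$.

\begin{theorem}\label{thm:words}
Let $\cW$ be a large factorial set of words in a finite ordered alphabet. Then there is a set $\cT$ of finite sequences of words, containing the empty sequence, such that for every $(u_1,\ldots,u_j)\in\cT$,
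\begin{enumerate}
\item the $u_i$ are regular and of even degree, $u_1\succ\cdots\succ u_j$, and $u_1\cdots u_j\in\cW$;
\item the set of words $u$ with $(u,u_1,\ldots,u_j)\in\cT$ is large.
\end{enumerate}
\end{theorem}

Finite unions and finite products of small sets are small. If $S$ is small and $S(1/\lambda)<1$, then $S(t)<1$ for some $t>1/\lambda$. So in that case the set $S^*$ of all products of words in $S$ is small. In the following lemma the alphabet may be infinite, provided that the number of letters in each degree is bounded. Such an alphabet is a small set.

\begin{lemma}\label{lemma:minimal}
Every large factorial set contains a minimal large factorial set $\cM$. For each nonempty $w\in\cM$, the set $\cM_w$ of words in $\cM$ that do not have $w$ as a factor is small.
\end{lemma}

\begin{proof}
Let $C_n$ be the set of words of degree at least $n$ whose proper prefixes have degree less than $n$. It is small. Let $S$ be factorial. Each word in $S$ is a product of words in $S\cap C_n$, followed by a word of degree less than $n$. So $S$ is small if $(S\cap C_n)(1/\lambda)<1$ for some $n$. Conversely, if $S$ is small then these numbers tend to $0$. Thus $S$ is large if and only if $(S\cap C_n)(1/\lambda)\geq1$ for all $n$. Since $C_n(1/\lambda)$ converges, this condition passes to the intersection of a chain, and Zorn's lemma gives $\cM$. Finally, $\cM_w$ is a proper factorial subset of $\cM$.
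\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:words}]
By Lemma~\ref{lemma:minimal} we may assume that $\cW$ is minimal.

\emph{Step 1: blocks.} We use a decomposition familiar from $\beta$-expansions \cite{parry}. Each nonempty $w\in\cW$ is a prefix of infinitely many words in $\cW$. Otherwise, cutting just before the first occurrence of $w$ would show that $\cW$ lies in the product of $\cW_w$ and a finite set. So we can define an infinite word $s=s_1s_2\cdots$ by letting $s_{h+1}$ be the largest letter with $s_1\cdots s_{h+1}\in\cW$. Every $w\in\cW$ is either a prefix of $s$ or satisfies $w\prec s$.

A \emph{block} is a word $s_1\cdots s_ha$, where $h\geq0$ and $a$ is a letter smaller than $s_{h+1}$. The set $B$ of blocks is totally ordered by $\prec$, and shorter blocks are smaller than longer ones. In particular, no block is a prefix of another, and so factorizations into blocks are unique. The number of blocks in each degree is at most the number of letters. Moreover,
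\begin{equation}\label{eq:suffix}
v\prec s\quad\text{for every nonempty suffix $v$ of a block.}
\end{equation}
Indeed, $v=s_{i+1}\cdots s_ha\prec s_{i+1}\cdots s_{h+1}$, and the last word lies in $\cW$.

Every word in $\cW$ is a product of blocks followed by a prefix of $s$. So $\cW\cap B^*$ is large. It is also factorial as a set of words in the alphabet $B$. Apply Lemma~\ref{lemma:minimal} over this alphabet to obtain $\cM\subset\cW\cap B^*$. Factors and prefixes of words in $\cM$ will be taken over $B$, unless we say otherwise.

For $b\in B$, let $\cM^{b}$ be the set of words in $\cM$ having no block larger than $b$. Let $s'$ be the prefix of $s$ with as many letters as $b$. By \eqref{eq:suffix}, no word in $\cM^b$ has $s'$ as a factor in the original alphabet. So $\cM^b\subset\cW_{s'}$ is small.

\emph{Step 2: regular words.} Let $\cR$ be the set of nonempty words in $\cM$ whose first block is strictly larger than all their other blocks. Nonempty prefixes of words in $\cR$ lie in $\cR$.

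Every $u\in\cR$ is regular in the original alphabet. To see this, let $b$ be its first block. A proper suffix that starts at the beginning of a block starts with a block smaller than $b$. Any other proper suffix starts with a nonempty suffix $v$ of a block, where $v$ has fewer letters than $b$. Since $b$ agrees with $s$ except in its last letter, \eqref{eq:suffix} gives $v\prec b$.

We claim that $\cR$ is large. If not, there is a block $b$ such that the set $\cR'$ of words in $\cR$ with first block larger than $b$ satisfies $\cR'(1/\lambda)<1$. Cut a word in $\cM$ before each block that is larger than $b$ and at least as large as all the preceding blocks. This shows that $\cM\subset\cM^b(\cR')^*$, which is small. The claim follows.

For $w\in\cM$ put
\[
\cR/w=\{u\in B^*: u\text{ is nonempty and }uw\in\cR\}.
\]
This set is also large. For the empty word it is $\cR$. Let $w$ be nonempty. Given a word in $\cR$, cut it after the last occurrence of $w$ that does not involve the first block. If there is no such occurrence, cut it after the first block. This gives $\cR\subset\bigl(B\cup(\cR/w)w\bigr)\cM_w$. Since $B$ and $\cM_w$ are small, $\cR/w$ is large.

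\emph{Step 3: parity.} Call a word even or odd according to its degree. For $u\in\cR/w$ we have
\begin{equation}\label{eq:quotient}
\bigl(\cR/(uw)\bigr)u\subset\cR/w .
\end{equation}
We claim that there is a $w_0\in\cM$ such that the even part of $\cR/(uw_0)$ is large whenever $u$ is empty or is an even word in $\cR/w_0$.

Suppose first that the odd part of $\cR/w_0$ is small for some $w_0\in\cM$. For $u$ as in the claim, \eqref{eq:quotient} shows that the odd part of $\cR/(uw_0)$ is small. By Step 2 its even part is large. Suppose instead that the odd part of $\cR/w$ is large for all $w\in\cM$. Given $w$, apply \eqref{eq:quotient} with an odd $u\in\cR/w$. It shows that the even part of $\cR/w$ is large as well, so any $w_0$ will do.

Now let $\cT$ be the set of sequences $(u_1,\ldots,u_j)$, $j\geq0$, of nonempty even words in $B^*$ such that $u_i\cdots u_jw_0\in\cR$ for every $i$. Each $u_i$ is then in $\cR$, and so is regular. The first block of $u_i$ is larger than that of $u_{i+1}$, so $u_i\succ u_{i+1}$. Also $u_1\cdots u_j\in\cM\subset\cW$. This proves (1). The set in (2) is the even part of $\cR/(u_1\cdots u_jw_0)$, which is large by the choice of $w_0$.
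\end{proof}

\end{document}
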